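# Every open Riemann surface is a properly embedded minimal surface in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open conformal surface, orientable or not, admits a proper conformal minimal embedding into $\mathbb R^4$. This proves a conjecture of Alarcón and Forstnerič. The dimension is optimal.

## 1. Introduction

Alarcón, Forstnerič and López [5] proved that every open Riemann surface admits a proper conformal minimal embedding into $\mathbb R^5$, and a proper conformal minimal immersion with simple double points into $\mathbb R^4$. Vrhovnik [14] refined the embedding theorem, again in dimensions at least five. Whether dimension four suffices is Problem 1.3 of [5], and the affirmative answer is Conjecture 1.2 of [3].

To my knowledge, the best previous results in dimension four are the following.

* Special classes of Riemann surfaces embed properly as complex curves in $\mathbb C^2$ [4, 10, 11, 12]. As observed in [3], all conformal types then known to embed properly and minimally in $\mathbb R^4$ were also known to embed as complex curves.
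* Every orientable topological type occurs, without control of the conformal structure (Alarcón–López [7]).
* Every open Riemann surface has a proper harmonic, not necessarily conformal, embedding into $\mathbb R^4$ (Alarcón–López [8]). For nonorientable surfaces even this was left open in [8]. A properly embedded minimal Möbius strip appears in [6].

**Theorem.** *Every connected open surface $M$ with a conformal structure admits a proper conformal minimal embedding into $\mathbb R^4$.*

This settles the conjecture and the nonorientable question of [8]. Dimension three fails already for the disc [13]. The theorem does not decide Forster's conjecture on holomorphic embeddings into $\mathbb C^2$.

**Method.** We construct $X=(X_0,\dots,X_3)=\operatorname{Re}\int\phi$, where $\phi$ is a nowhere vanishing holomorphic $\mathbb C^4$-valued 1-form with $\sum\phi_j^2=0$. The key tool is the one used by Castro-Infantes [9] for interpolation, building on [1] and on the period dominating sprays of [2]. Freeze all components except $\phi_0,\phi_k$, and let $H$ be minus the sum of the squares of the frozen ones. In a chart,
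$$\phi_0+i\phi_k=e^{\lambda},\qquad \phi_0-i\phi_k=He^{-\lambda}\tag{1}$$
solves the null equation for every $\lambda$, and a spray in $\lambda$ corrects the periods.

We use (1) to join explicit minimal surfaces across thin noncompact channels. Inside a channel, $X_0$ and $X_k$ are almost uncontrolled. However, one frozen coordinate distinguishes the curves of a foliation, and the other is strictly monotone along all of these curves except those very near one line. Near that line we control $\lambda$ directly. As in [8], double points are never created, so none need to be removed.

Until Section 8, $M$ is a Riemann surface. In a chart $\zeta=x+iy$ we identify $(1,0)$-forms with their coefficients. The letters $c,C$ denote positive constants.

## 2. Cutting the surface

An *end chart* is a holomorphic chart onto a half-strip $\{\alpha<x<\alpha',\ y>y_0\}$ whose closed sub-half-strips are closed in $M$. A *polygon* is a closed subset of $M$ with piecewise smooth boundary, homeomorphic to a closed disc minus a finite nonempty set of boundary points. We require each end, or *cusp*, to have the form $\{x_-(y)\le x\le x_+(y)\}$ in an end chart, with $x_\pm(y)$ tending to distinct limits in $(\alpha,\alpha')$.

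By extremal length, a Riemann map sends each cusp to a point. Thus a bigon is conformally a closed strip, and a quadrilateral is a rectangle minus its vertices.

Let $\psi$ be holomorphic on a cusp, with $\operatorname{Re}\psi$ bounded and equal to distinct constants on the two sides. By Phragmén–Lindelöf, $\operatorname{Re}\psi-(bx+b')\to0$ as $y\to\infty$, for some $b\ne0$ and $b'$. We call such a function *asymptotically affine*.

A *line* is a properly embedded arc $\ell=\{x=x_\ell\}$ in a chart onto a vertical strip, the chart being asymptotically affine at both ends. Its *collars* are the closed substrips $|x-x_\ell|\le r$. We use two consequences of the asymptotic statement.

**(T1)** Let a line $\ell$ be a side of a polygon. Let $\psi$ be holomorphic on the polygon, with $\operatorname{Re}\psi$ bounded, constant on each side, different on adjacent sides, and extremal on $\ell$. Then $\psi$ extends by reflection to a collar of $\ell$. On a thin collar its derivatives are bounded and $|\psi'|\ge c$, by Hopf's lemma and, at the ends, Vitali's theorem applied to translates. So $\psi$ is another chart for the line.

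**(T2)** If $z$ maps the interior of a polygon conformally onto $\mathbb D$, then $e^{-Cy}\le|dz/d\zeta|\le e^{-cy}$ for large $y$ on closed substrips strictly inside a cusp. Indeed, the logarithm of a suitable Möbius transform of $z$ is asymptotically affine.

**Lemma 1.** *$M$ is a locally finite union of quadrilaterals and bigons ("bands") with disjoint interiors. Every side is a line shared by a quadrilateral and a band.*

*Proof.* Let $T$ be the 1-skeleton of a smooth triangulation. Exhaust its vertices by finite sets $\emptyset=W_0\subset W_1\subset\cdots$ such that $T\setminus W_j$ has no finite component. For $v\in W_{j+1}\setminus W_j$, select the first edge of a shortest path in $T\setminus W_j$ from $v$ to a vertex outside $W_{j+1}$. Following selected edges leads to infinity, and only finitely many vertices lead to a given one. So these edges form a spanning forest of one-ended trees.

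Disjoint regular neighbourhoods of the trees are closed topological half-planes. The remaining parts of the other edges cut the complement into compact discs. Their endpoints mark a bi-infinite discrete sequence $(b_j)$ on the boundary of each half-plane.

Uniformizing its double shows that each half-plane is conformally $\mathbb H\cup\mathbb R$ or $\mathbb H\cup(0,\infty)$, where $\mathbb H$ is the upper half-plane. In the first case, cut along the vertical rays from the $b_j$. In the second, cut along the hyperbolic geodesics from $b_j$ to $-b_j$ and from $-b_j$ to $-b_{j+1}$, and fill the half-discs under the latter with ideal triangles by repeated bisection. This gives a locally finite decomposition into polygons whose cusps are vertical half-strips in end charts.

Cut polygons with more than four cusps along diagonals that are eventually vertical. From a polygon with $j\le3$ cusps, cut off $4-j$ disjoint vertical half-strips inside one cusp, leaving a quadrilateral. Repeat inside these new monogons, at heights tending to infinity. Now all polygons are quadrilaterals, and the decomposition is still locally finite.

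Finally, surround the sides by disjoint, locally finite bigons that are vertical half-strips near their ends. Uniformize each as $|x|\le1$, and take $|x|\le1/2$ as a band. ∎

All later strip charts are asymptotically affine in these end charts. Hence the finite unions of adjacent pieces and collars used below are polygons.

## 3. Harmonic models

### 3.1. Pinched functions

Let $P=\operatorname{Re}g$ be harmonic on a collar of $\ell$. Put $a(y)=P_x(x_\ell,y)$ and $w=1+|a|$. We call $P$ *pinched* along $\ell$ if it is constant on $\ell$ and
$$a'\ge cw,\qquad |g'|+|g''|+|g'''|\le Cw(y)\quad\text{on the collar}.$$
The basic example is $\sin x\sinh y=\operatorname{Re}(i\cos\zeta)$ along $x=0$. The notion is invariant under $\zeta\mapsto-\zeta$. The function $a$ has exactly one zero and grows at most exponentially.

**Lemma 2.** *Let $P$ be pinched and $a(y_1)\ne0$. There is $r\in(0,1/2)$ such that, for $|x-x_\ell|\le r$ and $|x_1-x_\ell|\le r$:*

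1. *$|P_y|\ge c|x-x_\ell|w$, and $yP_x>0$ for large $|y|$;*
2. *with $g_1=i\cos(\zeta-x_1-iy_1)$, we have $\operatorname{Re}(g'^2+g_1'^2)\ge c(1+|g'|^2+|g_1'|^2)$.*

*Proof.* Taylor's formula gives $g'=a+O(rw)$ and $P_y=(x-x_\ell)a'+O(|x-x_\ell|^2w)$. Likewise $g_1'=b+O(r(1+|b|))$, where $b=\sinh(y-y_1)$. Since $a,b$ are real and $a^2+b^2\ge c$, both claims follow for small $r$. ∎

### 3.2. Pieces

For $\Lambda\ge1$ put
$$f_\Lambda(\zeta)=1-\frac{2\zeta}{\pi}+i\Lambda\cos\zeta,\qquad 0\le x\le\pi .$$
Colour the side $x=0$ red and the side $x=\pi$ blue. Then $\operatorname{Re}f_\Lambda$ is pinched along the red side and $-\operatorname{Re}f_\Lambda$ along the blue side, both with value $1$. Moreover,
$$\operatorname{Re}(if_\Lambda')=\Lambda\sin x\cosh y.\tag{2}$$
Integration along segments shows that $f_\Lambda$ is injective in the open strip. Its derivative has one zero on each side.

A *strip piece* is a bigon identified with this strip and equipped with $f=f_1$.

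Each quadrilateral of Lemma 1 will be a *vertex piece*. Its quotient by the half-turn about its centre $o$ is a strip. This gives a double covering $\zeta$ of $0\le x\le\pi$, branched at $o$, and we may take $\zeta(o)=\alpha\in(0,\pi)$. Pull back the colours, and put $f=f_\Lambda\circ\zeta$.

Let $m=\sin(\alpha/2)$ and $m'=\cos(\alpha/2)$. The function $\vartheta$ defined by $\cos\zeta=\cos\alpha+2\vartheta^2$ maps the interior of the piece conformally onto the plane slit along $\pm[m,\infty)$ and $\pm i[m',\infty)$. Set
$$\xi_3=m\arcsin(\vartheta/m),\qquad \xi_2=m'\arcsin(-i\vartheta/m'),\qquad s_k=\operatorname{Re}\xi_k .$$
Then $s_3=\pm m\pi/2$ on the red sides and $s_3=0$ on the blue sides. Similarly $s_2=\pm m'\pi/2$ on the blue sides and $s_2=0$ on the red sides. At $o$, the form $df$ has a simple zero, $d\xi_3\ne0$, and
$$(d\xi_2)^2+(d\xi_3)^2=O(\vartheta^2)\,d\vartheta^2.\tag{3}$$

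The value of $f$ determines $\pm\vartheta$, and $s_3,s_2$ have the signs of $\operatorname{Re}\vartheta,\operatorname{Im}\vartheta$. Hence
$$(f,s_2,s_3)\ \text{is an injective immersion of the interior of the piece.}\tag{4}$$

By (T1), $\xi_3$ is a chart along each red side $\{s_3=b\}$, and $\zeta(\xi_3)$ has bounded derivatives there. Also
$$\cos\zeta=1-m^2+m^2\cos\big(2(\xi_3-b)/m\big).$$
The same formula holds for $-\cos\zeta,\xi_2,m'$ along the blue sides. We can therefore fix $\Lambda$ so large that $\operatorname{Re}f$ is pinched along the red sides in the chart $\xi_3$, and $-\operatorname{Re}f$ along the blue sides in the chart $\xi_2$.

### 3.3. Zones

We divide each band into strip pieces and *zones*. A zone is a strip $x_0\le x\le x_2$ in a chart, lying between two pieces whose facing sides have the same colour. This is the colour of the zone. It carries a middle line $x=x_1$ and a number $y_1$.

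Let $P_0,P_2$ be the functions $\operatorname{Re}f$ of the left and right pieces if the zone is red, and $-\operatorname{Re}f$ if it is blue. We require:

**(Z1)** For $j=0,2$, the function $P_j$ is pinched along $x=x_j$, and Lemma 2 applies with $y_1$ and some $r>2|x_1-x_j|$.

**(Z2)** Next to a vertex piece, the zone chart is $\xi_3$ (red) or $\xi_2$ (blue). The zone chart extends, with bounded real part, over each adjacent strip piece and a collar of its far side.

First, attach a thin zone outside each side of each vertex piece, choosing $y_1$ and making the width less than $r/2$ for that side. Uniformize the rest of each band as a vertical strip.

Next, partition an interval into subintervals whose adjacent length ratios lie in $\{1,2^{\pm1},4^{\pm1}\}$. Shrink each about its centre by a factor $1-\theta$, and identify the convex hull of the results affinely with the base of the strip. The strips over the shrunken intervals are the strip pieces. Their charts are affine functions of the band chart with real coefficients, chosen so that facing colours agree.

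The gaps are zones, with $x_1$ the midpoint and $y_1=0$. Normalize each gap's chart so that its left piece is $0\le x\le\pi$. For a small absolute constant $\theta$, the whole gap is narrower than $r/2$, so (Z1) holds.

Start with a partition into many equal intervals. The two extreme pieces then lie inside the reflected vertex charts, which gives (Z2). In such a chart, the coordinate of the extreme piece is $k\psi+\text{const}$, where $\psi$ is as in (T1) and $|k|$ is large. Consequently
$$a'=\big(k^2\psi'^2+O(|k|)\big)\cosh(\cdot),$$
and its function is pinched. Translate the band chart vertically so that $a(y_1)\ne0$ at both ends. In each of the two vertex zones, choose $x_1$ close to the strip piece. This gives (Z1).

Finally, subdivide a central interval of the partition into $2L$ intervals of relative lengths
$$2^{-2},2^{-3},\dots,2^{-L},\ 2^{-L},2^{-L},\ 2^{-L},\dots,2^{-3},2^{-2}.$$
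Bisect one of the two middle intervals if necessary to make the colours match. The integer $L$, one for each band, will be chosen in Section 7. It does not affect the data near the ends of the band.

### 3.4. Coordinate models

The pieces, joined by the zones, form a connected graph $\mathcal G$ of degree at most four. Number them $n_0,n_0+1,\dots$ in breadth-first order, starting at the middle of one subdivided interval, with $n_0\ge1$. Numbers of adjacent pieces differ by a factor of at most five. Let $D:\mathbb N\to\mathbb N$ be nondecreasing and unbounded. Both $n_0$ and $D$ will be chosen in Section 7.

From now on, "line" means one of the three lines of a zone, in the zone chart. Assign them the *types* $2,1,2$ in a red zone and $3,1,3$ in a blue zone. A *$k$-domain* is a component $\Omega$ of the complement of the lines of type $k$. On it we prescribe a model $u_\Omega$ for $X_k$.

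* A 1-domain consists of a piece and the adjacent half-zones. Put $u_\Omega=\operatorname{Re}f$.
* The interior of a red zone is a 2-domain, and that of a blue zone is a 3-domain. With $K$ specified below, put
$$u_\Omega=P_1:=K+\sin(x-x_1)\sinh(y-y_1).$$
* The remaining domains are *slab domains*. A slab 3-domain consists of a red zone and two strip pieces, or of a vertex piece, its two red zones and the two strip pieces beyond them. Slab 2-domains are the same with blue zones. By (Z2), the real part $s_\Omega$ of the zone chart is a bounded harmonic function on $\Omega$. Put
$$u_\Omega=-D(n)+2^{-n}+4^{-n}s_\Omega,\qquad n=n(\Omega).$$

Here $n(\Omega)$ is the number of a piece in $\Omega$, the vertex piece if there is one. Distinct slab $k$-domains thus have distinct numbers. A zone and its lines receive the number of an adjacent piece.

Each line $\ell=\{x=x_j\}$ carries the pinched function $P_\ell=P_j=\operatorname{Re}g_\ell$. Up to sign, it models a coordinate whose index differs from the type of $\ell$.

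For each zone, choose $\delta>0$ so small that the following hold.

* The $2\delta$-collars of all lines are disjoint and avoid the centres, and the models extend over them.
* Lemma 2 holds on each half-zone widened by $\delta$.
* Let $\Omega^+$ be the interior of the union of $\Omega$ and the $\delta$-collars of its sides. For a zone in a slab domain, $\{x_0-\delta\le s_\Omega\le x_2+\delta\}\cap\Omega^+$ is exactly the zone widened by $\delta$.

The *core* of a piece is the set $\varepsilon\le\operatorname{Re}\zeta\le\pi-\varepsilon$ in its own coordinate. Choose $\varepsilon>0$ so that it contains the part of the piece outside the $\delta/4$-collars.

For a middle line put $y_\ell=y_1+1$. For an outer line, take $y_\ell$ one unit above the zero of $a$ if the piece is on its left, and one unit below if the piece is on its right.

In each zone choose $Y$ greater than $|y_1|$ and all three $|y_\ell|+1$, so that $y\,\partial_xP_j>0$ for $|y|\ge Y$ and $j=0,2$ on the respective widened half-zones. Put $K=1+\sinh 2Y$. Then
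$$P_1\ge1\quad\text{wherever } |y|\le Y\text{ or }(x-x_1)y\ge0.\tag{5}$$

## 4. Channels and minimal models

Let $\gamma(t)=\tanh t+i(t-\tanh t)$. Since $\operatorname{Re}((1-i)\gamma')=1$ on $\mathbb R$, the map $\gamma$ is injective on a thin strip about $\mathbb R$. The *channel* $\mathcal C_\ell$ is the image of
$$\tau=\tau_1+i\tau_2\longmapsto x_\ell+iy_\ell+\omega\,\gamma(i\nu\tau),\qquad|\tau_1|\le10 .$$
It runs up the left of $\ell$, crosses it, and continues up its right. For a small absolute constant $\nu$:

**(C1)** $|x-x_\ell|\le2\omega$ on $\mathcal C_\ell$. Where $|y-y_\ell|\ge\omega$, the number $x-x_\ell$ has the sign of $y-y_\ell$ and modulus at least $\omega/2$.

**(C2)** $\ell\cap\mathcal C_\ell$ is a segment. In the $\tau$-plane it is a graph over $[-10,10]$ of slope at most $1/4$, along which $y$ increases with $\tau_1$.

Label the left side of the channel $+$ and the right side $-$. The $+$ side contains the upper half of $\ell$.

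Choose $\omega<\delta/10$ so small that the channel misses the cores and the zero of $a$ on $\ell$. For an outer line also require
$$P_\ell\ge\tfrac12\quad\text{on }\mathcal C_\ell.\tag{6}$$
This holds for $|y|\ge Y$ by (C1), and for $|y|\le Y$ by continuity. By (C1) and Lemma 2(1), $|g_\ell'|\ge c$ on every channel.

The closures $\Sigma$ of the components of $M\setminus\bigcup\mathcal C_\ell$ are the *cells*. There is one for each piece and one for each half-zone. Let $\widehat\Sigma$ be the union of $\Sigma$ and its adjacent channels. It is simply connected.

Define a model $X^0$ on $\widehat\Sigma$, with $\phi^0=2\partial X^0$, as follows. For $k=1,2,3$ use the corresponding $u_\Omega$, but replace each slab model by its constant $-D(n)$. On a piece cell put $X_0^0=\operatorname{Im}f$. On a half-zone cell put
$$\phi^0_0=-i\sqrt{g'^2+g_1'^2},$$
using Lemma 2(2) and the principal root. Normalize $X^0_0$ to vanish at the point $y=y_\ell$ of the middle line.

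Then $\sum(\phi_j^0)^2=0$. By the choice of $y_\ell$, an enlarged piece cell avoids the critical points of $f$ on the sides. Hence, on $\widehat\Sigma$,
$$|\phi_0^0|\ge c(1+|\phi^0|)\ \text{ away from a centre},\qquad |\partial_yX_0^0|\ge c|\phi_0^0|\ \text{ on thin collars of the lines}.\tag{7}$$

Consider a channel of type $k$, and write $F=X_0+iX_k$. The two adjacent models share their other two coordinates, so they have the form (1), with the same $H^0=-g_\ell'^2$ and with holomorphic functions $\lambda^0_\pm$ on $\mathcal C_\ell$. These functions grow at most exponentially in $|y|$, since their derivatives do.

In general, (1) gives
$$dF=\tfrac12\big(e^\lambda d\zeta+\overline{He^{-\lambda}d\zeta}\big).\tag{8}$$
Along $\ell$, with $H=H^0=-a^2$, this reads
$$F_y=V(y,\lambda):=\tfrac i2\,e^\lambda\big(1+a^2|e^{\lambda}|^{-2}\big).$$
Let $p_\pm=x_\ell+iy_\pm$ be the points of $\ell$ with $\tau_1=\pm5$.

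**Lemma 3.** *There are polynomials $\mu,q$ in $\zeta$, and branches of $\lambda_\pm^0$, with $\mu(p_\pm)=\lambda^0_\pm(p_\pm)$ and $q(p_\pm)=0$, such that:*

1. *The map*
$$\Delta^0(t)=\int_{y_-}^{y_+}V(y,\mu+tq)\,dy-F_+^0(p_+)+F^0_-(p_-),\qquad t\in\mathbb C,$$
*vanishes at $0$ and has invertible real differential $A$ there.*
2. *The curve $\Gamma_\ell$ that equals $F_-^0|_\ell$ for $y\le y_-$, equals $F^0_+|_\ell$ for $y\ge y_+$, and has derivative $V(y,\mu)$ in between, is a proper $C^1$ embedding $\mathbb R\to\mathbb C$.*

*Proof.* By (7), the two rays are properly embedded. They are also disjoint. At a middle line, $X_0^0$ is positive on one and negative on the other. At an outer line, $X_k^0\le-1$ on one and $X^0_k\ge1$ on the other, by (5).

Join the rays by an arc to form an embedded $C^1$ curve, making the arc longer than $\int_{y_-}^{y_+}|a|\,dy$. Choose a positive continuous function $\rho$ with end values $|e^{\lambda^0_\pm(p_\pm)}|$ such that $\int\frac12(\rho+a^2/\rho)\,dy$ is this length. Parametrize the arc with speed $\frac12(\rho+a^2/\rho)$. Its velocity is $V(y,\mu)$ for a continuous $\mu$ with $|e^\mu|=\rho$. Choose the branches of $\lambda_\pm^0$ to match $\mu$.

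Somewhere $\rho\ne|a|$, and there $\lambda\mapsto V(y,\lambda)$ has invertible differential. A narrow bump function $q$ at that point gives (1). Now approximate $\mu,q$ by polynomials with the same end values, and add a small multiple of $q$ to $\mu$ to restore $\Delta^0(0)=0$. This is a compactly supported $C^1$-small change of $\Gamma_\ell$, so (2) persists. ∎

We also need an almost holomorphic cutoff, a variant of the classical error-function construction.

**Lemma 4.** *For $N\ge1$ there is a smooth $\chi:\mathbb C\to\mathbb C$ that equals $0$ for $\tau_1\le-3$, equals $1$ for $\tau_1\ge3$, and is holomorphic for $|\tau_1|<2$. With absolute constants,*
$$|\chi-\mathbf 1_{\tau_1>0}|+|\bar\partial\chi|\le Ce^{-N-\tau_2^2}\qquad(2\le|\tau_1|\le3),\tag{9}$$
$$|\chi-\mathbf 1_{\tau_1>0}|\le Ce^{-cN\tau_1^2}\qquad\big(|\tau_2|\le|\tau_1|/2+N^{-1/2}\big).\tag{10}$$

*Proof.* Let $E(\tau)=c_N\int_{-\pi}^\tau e^{N(\cos u-1)}du$, normalized by $E(\pi)=1$. Then $c_N\le C\sqrt N$ and $E(\tau+2\pi)=E(\tau)+1$.

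For $-\pi\le\tau_1\le-2$ we have $|E'|\le c_Ne^{-N-0.4N\cosh\tau_2}$. So on this strip $E=\pm ib_N+O(e^{-N-\tau_2^2})$ for $\pm\tau_2\ge0$, where $b_N=O(e^{-N})$. Also $\operatorname{erf}(-i\tau)=\pm1+O(e^{-\tau_2^2})$ for $|\tau_1|\le\pi$ and $\pm\tau_2\ge0$. Hence $E-ib_N\operatorname{erf}(-i\tau)$ satisfies (9). Cut it off to $0$ and $1$ with fixed smooth functions of $\tau_1$.

In the region of (10), with $|\tau_1|\le\pi/2$,
$$\cos\tau_1\cosh\tau_2\le e^{(\tau_2^2-\tau_1^2)/2}\le e^{-\tau_1^2/4+1/N}.$$
For $\pi/2\le|\tau_1|\le\pi$ the left side is nonpositive. Thus $|E'|\le C\sqrt Ne^{-cN\tau_1^2}$. Integrating from $\pm\pi$ along the real axis and then vertically gives (10). ∎

## 5. Gluing

**Convention.** In Sections 5 and 6, each estimate concerns a bounded part of $\mathcal G$ around a piece with number $n$. Constants depend on the local data of Sections 3 and 4, including the nearby values of $D$, but not otherwise on the numbering. The symbol $o(1)$ refers to $n\to\infty$ with these data fixed, uniformly in the unknowns below. We impose finitely many conditions of the form "$n$ is large" at each piece. Section 7 shows that all of them can be met simultaneously.

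Choose Riemann maps $z_\Omega:\Omega^+\to\mathbb D$ vanishing at points $o_\Omega$ outside all the $\delta$-collars. Take $o_\Omega$ to be the centre if $\Omega$ contains a vertex piece. Also choose a Riemann map $z_\ell$ of the open $\delta$-collar of each line.

The unknowns are functions $h_\Omega,h_\ell\in C(\overline{\mathbb D})$ and numbers $t_\ell\in\mathbb C$. We require
$$\|h_\Omega\|_\infty\le e^{-n(\Omega)^{3/2}},\qquad \|h_\ell\|_\infty\le e^{-n(\ell)^{3/2}}.$$
Each $t_\ell$ ranges over a closed disc about $0$ on which $|t-A^{-1}\Delta^0(t)|\le|t|/2$. Let $\mathcal K$ be the product of these balls and discs, with the product topology.

**Forms on cells.** Put $\sigma_\Omega=z_\Omega^2\,h_\Omega(z_\Omega)\,dz_\Omega$. If $\Omega_1,\Omega_2,\Omega_3$ are the domains belonging to a cell $\Sigma$, define on $\widehat\Sigma$
$$\phi_k=2\partial u_{\Omega_k}+\sigma_{\Omega_k}\quad(k=1,2,3),\qquad
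\phi_0=\phi_0^0\sqrt{-\frac{\phi_1^2+\phi_2^2+\phi_3^2}{(\phi_0^0)^2}} .$$
The radicand is continuous and uniformly $1+o(1)$. Away from centres this follows from (7) and (T2). At a centre it follows from (3), since both slab domains have the same number and each $\sigma_\Omega$ is $O(\vartheta^2)$. We take the principal root.

**Forms on channels.** In a channel of type $k$, the forms $\phi^\pm$ of the two cells have the same frozen components, and $H=H^0(1+o(1))$. They are given by (1) with $\lambda_\pm=\lambda^0_\pm+o(1)$ uniformly. Indeed, the larger of $\phi_0^0\pm i\phi_k^0$ undergoes a relative change $o(1)$, and so does their product.

Take $\chi$ from Lemma 4 with $N=n(\ell)^2$, and put
$$\chi_+=\chi(\tau-\tau(p_+)),\qquad\chi_-=1-\chi(\tau-\tau(p_-)),\qquad\chi_*=1-\chi_+-\chi_-,$$
$$\lambda_*=\mu+t_\ell q+h_\ell(z_\ell),\qquad \lambda=\chi_-\lambda_-+\chi_*\lambda_*+\chi_+\lambda_+ .$$
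Define $\phi_0,\phi_k$ in the channel by (1). Together with the forms on the cells, this gives a continuous null form $\phi$ on $M$. It has no zeros: $H\ne0$ in channels, $\phi_0\ne0$ in cells away from centres, and $\phi_3\ne0$ at centres.

**Holomorphicity equations.** The function $G=\sum_j\lambda_j\,\partial_{\bar\zeta}\chi_j$ is supported on
$$S_\pm=\{7\le\pm\tau_1\le8\},\qquad S_*=\{2\le|\tau_1|\le3\},$$
and $\chi_j=1+o(1)$ on $S_j$. Define functions on $\mathbb D$, using $z_\Omega$ and $z_\ell$ respectively, by
$$\alpha_\Omega=\frac{i\phi_0^\pm G}{\chi_\pm z_\Omega^2|z_\Omega'|^2}\ \text{ on }S_\pm,\qquad
\alpha_\ell=-\frac{G}{\chi_*\overline{z_\ell'}}\ \text{ on }S_*,$$
and by zero elsewhere. The first formula is used at each boundary line of $\Omega$, with the sign of the side on which $\Omega$ lies.

In a channel, $|\tau_2|\ge c|y|-C$. By (9), the derivatives $\bar\partial\chi_j$ have Gaussian decay, while all other factors grow at most exponentially, by (T2). Therefore
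$$\|\alpha_\Omega\|_\infty+\|\alpha_\ell\|_\infty\le Ce^{-cn^2}.\tag{11}$$
These functions depend continuously on the unknowns in the supremum norm.

**Period equations.** For a $k$-domain $\Omega$, let $E_\Omega$ be the corresponding component of the complement of the open channels of type $k$. It is simply connected. Define
$$X_k=u_\Omega+\operatorname{Re}\int_{o_\Omega}\sigma_\Omega\ \text{ on }E_\Omega,\qquad
X_0=X_0^0(o_\Sigma)+\operatorname{Re}\int_{o_\Sigma}\phi_0\ \text{ on }\Sigma,\tag{12}$$
where $o_\Sigma$ is a base point. For now, use (12) only at the endpoints of the segments $\ell\cap\mathcal C_\ell$, integrating along fixed paths.

Let $\Delta_\ell$ be the integral of $\operatorname{Re}\phi_0+i\operatorname{Re}\phi_k$ upwards along this segment, minus the increment of $F$ prescribed by (12). By (C2) and (10), the cutoffs are bounded on the segment and converge almost everywhere to the indicators of its three parts. Hence
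$$\Delta_\ell=\Delta^0(t_\ell)+o(1).\tag{13}$$

**The fixed point.** The Cauchy transform $\mathcal T:L^\infty(\mathbb D)\to C(\overline{\mathbb D})$ is compact, takes values in $W^{1,p}$ for all finite $p$, and satisfies $\partial_{\bar z}\mathcal T\alpha=\alpha$. By (11) and (13), when the numbers are large,
$$(h_\Omega,h_\ell,t_\ell)\longmapsto(\mathcal T\alpha_\Omega,\ \mathcal T\alpha_\ell,\ t_\ell-A^{-1}\Delta_\ell)$$
maps $\mathcal K$ into itself. It is continuous, since each component depends continuously on finitely many unknowns, and its image is relatively compact. The Schauder–Tychonoff theorem gives a fixed point.

At this point, $\sigma_\Omega$ is holomorphic near $E_\Omega$. So $\phi$ is holomorphic near the cells, and the frozen components are holomorphic in each channel. Differentiating $(\phi^\pm_0)^2+(\phi_k^\pm)^2=H$ gives
$$\partial_{\bar\zeta}\lambda_\pm=i\,\partial_{\bar\zeta}\phi_k^\pm/\phi_0^\pm .$$
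Our definitions therefore yield $\chi_j\partial_{\bar\zeta}\lambda_j=-\mathbf 1_{S_j}G$ for $j=-,*,+$. Summing gives $\partial_{\bar\zeta}\lambda=0$. By Weyl's lemma, $\phi$ is holomorphic on $M$.

Moreover, every $\Delta_\ell$ vanishes, so the primitives (12) join across the channels. We obtain a conformal minimal immersion $X:M\to\mathbb R^4$. By (13), $t_\ell=o(1)$.

## 6. The immersion is a proper embedding

By (T2), every point of $E_\Omega$ is joined to $o_\Omega$ within $E_\Omega$ by a path of bounded $z_\Omega$-length. Thus
$$\|X_k-u_\Omega\|_{C^1(E_\Omega)}\le Ce^{-n(\Omega)^{3/2}}.\tag{14}$$
Derivatives are measured in the piece and zone charts, and in $\vartheta$ near a centre.

**Step 1: slabs.** For a slab $k$-domain with number $n$, put
$$v_\Omega=4^n\big(X_k+D(n)-2^{-n}\big).$$
By (14), $v_\Omega-s_\Omega=o(n^{-10})$ in $C^1(E_\Omega)$. For large $n$,
$$X_k(E_\Omega)\subset-D(n)+2^{-n}\big[\tfrac34,\tfrac54\big].\tag{15}$$
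These intervals are negative and pairwise disjoint.

For $k=2,3$, let $R_k$ be the union of the $E_\Omega$ over slab $k$-domains. Then $M=R_2\cup R_3$, and every piece cell lies in $R_2\cap R_3$.

**Step 2: signs.** We claim that
$$\max(X_1,X_2)>0\ \text{ on }M\setminus R_2,\qquad \max(-X_1,X_3)>0\ \text{ on }M\setminus R_3.\tag{16}$$

A point outside $R_2$ lies in one of the two outer channels of a red zone, or between them. In those channels $X_1>0$, by (6) and (14). Between them, (5) and (14) give $X_2>0$, except possibly in two cases.

If $x<x_1$ and $y>Y$, then by (C1) the point lies in the left half-zone cell and has $x>x_0$. Since $\partial_xP_0>0$ there, $P_0\ge1$ and $X_1>0$. If $x>x_1$ and $y<-Y$, the same argument applies to $P_2$. Blue zones are symmetric, which proves (16).

It follows that *two points with the same image both lie in $R_2$ or both lie in $R_3$*. Otherwise one lies outside $R_2$ and the other outside $R_3$. Their common image then has $X_2<0$ and $X_3<0$ by (15), and (16) forces both $X_1>0$ and $X_1<0$.

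**Step 3: level curves.** Fix a zone in a slab domain $\Omega$, and let $\kappa\in[x_0-\delta/2,x_2+\delta/2]$. By Step 1 and the choice of $\delta$, the set $\{v_\Omega=\kappa\}\subset E_\Omega$ is a single graph
$$x=x(y),\quad y\in\mathbb R,\qquad |x(y)-\kappa|+|x'(y)|=o(n^{-10}).$$
We show that $X$ is injective on it and tends to infinity at its ends, uniformly in $\kappa$.

Let $\ell$ be the middle line if $|\kappa-x_1|\le\delta/2$, and otherwise the outer line on the same side as $\kappa$. Let $X_j$ be the coordinate modelled by $\pm P_\ell$. The curve avoids all channels of type $j$, so (14) controls $X_j$ along the whole curve. Recall that $N=n(\ell)^2$.

*Suppose $|\kappa-x_\ell|\ge1/N$.* Lemma 2(1) gives
$$\Big|\frac{d}{dy}X_j(x(y),y)\Big|\ge\frac{cw}{N}-o(n^{-10})\,w\ge\frac{c}{2N}.$$
This proves both assertions.

*Suppose $|\kappa-x_\ell|<1/N$.* Let $k$ be the type of $\ell$, and consider $F=X_0+iX_k$ along the curve. The curve is within $2/N$ of $\ell$. By (C2), estimate (10) therefore applies to both cutoffs where it crosses the channel. Since $\mu(p_\pm)=\lambda^0_\pm(p_\pm)$ and $t_\ell=o(1)$, formula (8) shows that
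$$F(x(y),y)\longrightarrow\Gamma_\ell(y)\quad\text{in }C^1_{\rm loc}(\mathbb R),$$
uniformly in $\kappa$ as $n\to\infty$.

The ends $|y|\ge Y$ lie in cells. On each, $|dX_0/dy|\ge c$ by (7). The two ends have disjoint images far out, because they carry opposite signs of $X_0$ for a middle line and of $X_k$ for an outer line.

Suppose there were double points for arbitrarily large $n$, with the same local data. They could not stay bounded, since $\Gamma_\ell$ is an injective immersion. If one point of the pair diverged, then so would the other, by the bound on $dX_0/dy$. They could lie neither in the same end nor in opposite ends. Hence $F$ is injective for large $n$.

**Step 4: cores.** On a core, $W=X_1+iX_0$ converges to $f$ in $C^1_{\rm loc}$. Away from a centre, $dW=df+o(|df|)$ uniformly. On a vertex core, the two normalized slab coordinates also converge to $s_2,s_3$ in $C^1$. By (2) and (4), $X$ is injective on any fixed compact part of the core for large $n$.

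In the cusps of the core, $X_1\to\pm\infty$ with the sign of $\operatorname{Im}\zeta$. In a vertex core, the two cusps over the same end of the strip carry opposite signs of $s_3$. There $|s_3|-\frac m2(\pi-\operatorname{Re}\zeta)\to0$, so $|s_3|$ stays away from zero. Thus a divergent sequence of double points would have both points far out in the same cusp.

That cusp is a convex half-strip on which $\operatorname{Re}(if')\ge c|f'|$, by (2). Integration along segments shows that $W$ is injective there. Hence, for large $n$, the map $X$ is injective and proper on the whole core.

**Step 5: conclusion.** Suppose $X(p)=X(p')$. By Steps 1 and 2, both points lie in $E_\Omega$ for a single slab domain, and they have the same value of $v_\Omega$. If this value belongs to one of the intervals of Step 3, then $p=p'$.

Otherwise both points lie in the same piece cell, because those intervals separate the values of $v_\Omega$ on the remaining parts of the different piece cells of $\Omega$. Now apply the same reasoning to the other slab domain of that piece. Either Step 3 applies, or both points lie in the core and Step 4 applies. So $X$ is injective.

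By (15), and because $D\to\infty$, the preimage of a ball lies in finitely many sets $E_\Omega$. Each is covered by finitely many cores and finitely many of the families of curves in Step 3, on which $X$ is proper. Therefore $X$ is a proper embedding.

## 7. Meeting all the conditions simultaneously

There is an absolute constant $r_0$ such that every choice and estimate at a piece involves only pieces and zones within distance $r_0$ in $\mathcal G$. The *configuration* at the piece is the isomorphism class of the data of Sections 3.2 and 3.3 within that distance.

Make the subsequent choices by fixed local rules. Isomorphic configurations then receive the same collars, cores, channels, Riemann maps and paths. For given nearby values of $D$, they also receive the same polynomials and discs.

In Section 3.3, start with at least $10r_0$ equal intervals in every band. Then:

* At distance greater than $r_0$ from all vertex pieces, only finitely many configurations occur. Indeed, the charts are related by real affine maps and there are finitely many length ratios. Call these configurations *standard*.
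* The finitely many configurations within distance $r_0$ of a given vertex piece do not depend on the integers $L$.

So we can list all possible configurations $\mathfrak c_1,\mathfrak c_2,\dots$ before choosing $D$, $n_0$ or any $L$.

The numbers near a piece numbered $n$ lie in $[n/B,Bn]$, where $B=5^{r_0}$. Sections 5 and 6 provide a threshold $n(\mathfrak c,d)$ such that all conditions at that piece hold whenever its configuration is $\mathfrak c$, the nearby values of $D$ lie in $\{1,\dots,d\}$, and $n\ge n(\mathfrak c,d)$.

Choose a strictly increasing sequence $T_d\ge\max_{i\le d}n(\mathfrak c_i,d)$, and put
$$D(n)=\max\big(\{1\}\cup\{d: BT_d\le n\}\big).$$
For fixed $i$ and large $n$, the integer $d=D(Bn)$ satisfies $d\ge i$ and $n\ge T_d$. Hence, with this $D$, all conditions for $\mathfrak c_i$ hold once $n$ exceeds some $n^*(\mathfrak c_i)$.

Take $n_0$ above the thresholds of the standard configurations. For each band, take $L-1$ above the thresholds of all configurations within distance $r_0$ of the vertex pieces at its ends.

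A path from the initial piece to such a neighbourhood of a vertex piece crosses at least $L-1$ pieces in one of the bands at that vertex. The number of a piece is at least its distance from the initial piece. So every piece has a number above its threshold. This proves the theorem for orientable $M$.

## 8. Nonorientable surfaces

Lemma 1 holds unchanged with conformal charts. Orient each vertex piece arbitrarily. On a band whose two ends induce the same orientation, proceed as before.

On any other band, choose a strip piece next to the subdivided interval. Use the band chart $\zeta$ to its left and $\bar\zeta$ to its right. Replace this piece and its two gaps by one *reversing zone*, choosing the parity of the partition so that the facing colours agree. By symmetry, suppose that they are red.

Normalize the discarded piece to be $0\le x\le\pi$. Give the four lines $x=x_0,0,\pi,x_2$ the types $2,1,1,2$. Use $\zeta$ for the first two and $\bar\zeta$ for the last two. The slab function is still $x$. The model for $X_2$ is
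$$P_1=K+\sin x\sinh y .$$
In the respective charts this has the form used in Section 3.4, with $y_1=0$ and $x_1=0$ or $\pi$. The two gaps are therefore ordinary half-zones.

The strip $0<x<\pi$ is a new 1-domain, with model $u_\Omega\equiv1$. On its cell put $X^0_0=\cos x\cosh y$, the harmonic conjugate of $P_1$. Choose the heights $y_\ell$ on its sides by the rule used for a piece. The enlarged cell then avoids the two critical points, and (7) holds.

In each adjacent half-zone cell, choose the sign and additive constant of $X_0^0$ so that the two rays at its type 1 line have disjoint $X_0$-ranges, tending to opposite infinities. The argument at the outer line does not depend on this choice. So Lemma 3 holds.

Where two local orientations disagree, replace a $(1,0)$-form by its conjugate, and conjugate $z_\Omega$ and $h_\Omega$ accordingly. Real parts are unchanged, so Section 5 applies as written.

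In Step 2, the only new points where $P_1<1$ have $0<x<\pi$ and $y<-Y$. They lie in the new cell, where $X_1=1+o(1)$. In Step 3, for $0\le\kappa\le\pi$, use the nearer type 1 line and $\partial_yP_1=\sin x\cosh y$. The other steps are unchanged. Reversing zones add only finitely many standard configurations, so Section 7 applies. This completes the proof. ∎
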